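\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\rm(\roman*),ref=\rm(\roman*),itemsep=3pt}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Ee}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\bB}{\mathbf B}
\newcommand{\bX}{\mathbf X}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ve}{\varepsilon}
\newcommand{\sig}{\square}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\osc}{\operatorname{osc}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Infinite geodesics in Brownian last-passage percolation]{Bi-infinite geodesics at all times and semi-infinite geodesics in all directions in Brownian last-passage percolation}
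\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that dynamical Brownian last-passage percolation (BLPP) has no exceptional times for bi-infinite geodesics. With probability one, there is no time and no direction in which a non-trivial bi-infinite geodesic exists. This holds for both the resampling dynamics and the Ornstein--Uhlenbeck dynamics. It settles a question left open by Bhatia, who showed that the exceptional times of the resampling dynamics have Hausdorff dimension zero. For the static model, we prove that every non-trivial semi-infinite geodesic is a Busemann geodesic, simultaneously in all directions. Each direction therefore carries one or two coalescing families, which answers a question of Sepp\"al\"ainen and Sorensen. Both proofs rest on the joint law of the Busemann functions in nearby directions.
\end{abstract}
\maketitle
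\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Brownian last-passage percolation}
In Brownian last-passage percolation (BLPP), an up-right path collects increments from a sequence of independent Brownian motions, and a geodesic is a path that collects as much as possible. The model comes from queuing theory \cite{GW,OY}, and its scaling limit is the directed landscape \cite{DOV}.

Building on \cite{ARS}, Sepp\"al\"ainen and Sorensen \cite{SSa} constructed the Busemann process of BLPP, and from it semi-infinite geodesics in all directions. Two central parts of their main theorem require the directions to be chosen in advance. In fixed directions there is almost surely no bi-infinite geodesic \cite[Theorem 3.1(vi)]{SSa}, and in a fixed direction all semi-infinite geodesics coalesce \cite[Theorem 3.1(vii)]{SSa}. We prove versions of both statements that cover all directions at once. The first is shown to persist at all times when the environment evolves.

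\subsection{Bi-infinite geodesics}
Non-trivial bi-infinite geodesics were ruled out in exponential last-passage percolation in \cite{BHS,BBS}, and recently in planar first-passage percolation in \cite{OAI}. In BLPP, Rassoul-Agha and Sweeney \cite[Theorem 5.4]{RSa} ruled out those that are locally leftmost or locally rightmost.

Under a stationary dynamics, an event of probability zero may still occur at exceptional times. For bi-infinite geodesics this is a borderline question. The origin lies on some geodesic of length $n$ with probability about $n^{-1/3}$, and such geodesics are renewed in time about $n^{-1/3}$ \cite{GH}. For BLPP under resampling, Bhatia \cite{Bha} proved that the exceptional times have Hausdorff dimension at most $1/2$, which implies non-existence in the static model. He then proved \cite{Bhb} that the dimension is zero, with a finer bound in terms of a gauge function, and that there are no exceptional times for a fixed direction. Whether exceptional times exist for random directions is stated as an open question in \cite[Section 1]{Bhb}, where it is also noted that the Ornstein--Uhlenbeck dynamics would need further estimates.

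\subsection{Semi-infinite geodesics in exceptional directions}
By \cite{SSb}, BLPP has a random countable dense set $\Theta$ of directions with at least two coalescing families of Busemann geodesics. Whether these directions carry any other geodesic is posed as an open problem in \cite{SSb}, and the answer is expected to be negative in \cite{RSa}. The corresponding ``no three geodesics'' property was proved by Coupier \cite{Cou} for exponential weights and by Busani \cite{Bus} for the directed landscape. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} have just proved it for lattice models with general weights. In the directed landscape, eternal solutions were classified in \cite{BhBS,RSb}.

\subsection{New results and techniques}
Our results are the following.
\begin{enumerate}
\item Dynamical BLPP has no non-trivial bi-infinite geodesic at any time (Theorem \ref{thm:bi}).
\item In static BLPP, all non-trivial semi-infinite geodesics are Busemann geodesics. Every limit of differences of passage times in a direction $\theta$ is a maximum of the two Busemann functions of $\theta$, shifted by constants (Theorem \ref{thm:semi}).
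\end{enumerate}

For (i), we introduce a Lipschitz function $G$ of the environment that vanishes when a bi-infinite geodesic is present. The main estimate is static:
\begin{equation}\label{eq:intro}
\Pp(G\le\sigma)\le C\sigma^2\log(1/\sigma).
\end{equation}
A test function built from $G$ then shows that the dynamics never visits $\{G=0\}$. The argument uses the divergence of $\sum_i 1/i$, so a higher power of the logarithm in \eqref{eq:intro} would not suffice.

To prove \eqref{eq:intro}, we compare passage times on the two sides of the origin with Busemann functions of nearby directions. At a single scale, this idea is due to Bal\'azs, Busani and Sepp\"al\"ainen \cite{BBS}. The use of static near-optimal paths to control the dynamics appears in \cite{GH,Bhb}. Our contribution is to make the comparison at all scales together, with a different direction at each scale. A correlation inequality (Lemma \ref{lem:peel}) merges the scales into one Brownian motion at no cost in probability.

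For (ii), we represent an eternal solution through the dual environment of a nearby direction. A third geodesic then forces two independent queues to be nearly empty, which is too unlikely to happen in any direction.

\subsection{Remaining questions}
Theorem \ref{thm:semi} is proved only for the static model. We do not determine whether it holds at all times of the dynamics. Nor do we treat dynamical lattice models.

\subsection{Organization of the paper}
Section \ref{sec:def} gives definitions and quotes the results we use. Section \ref{sec:main} states the main theorems. Section \ref{sec:buse} develops the properties of the Busemann process needed in both proofs. Sections \ref{sec:semi} and \ref{sec:bi} treat semi-infinite and bi-infinite geodesics, and can be read independently of each other. The appendices contain short proofs of standard facts.

\section{Definitions and previous results}\label{sec:def}

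\subsection{Preliminaries}
\begin{enumerate}
\item For $f:\R\to\R$, set $f(s,t)=f(t)-f(s)$. We write $f\preceq g$ if $f(s,t)\le g(s,t)$ for all $s<t$.
\item $\Omega$ is the space of sequences $\bB=\{B_r\}_{r\in\Z}$ of continuous functions with $B_r(0)=0$, with locally uniform convergence of each coordinate. Under $\Pp$, the $B_r$ are independent two-sided standard Brownian motions.
\item The \emph{symmetries} of $\Omega$ are the translations $B_r\mapsto B_{r+m}(a,a+\cdot)$, the scalings $B_r\mapsto\kappa^{-1/2}B_r(\kappa\,\cdot)$, and the rotation $\bB\mapsto\wt\bB$ given by $\wt B_r(t)=-B_{1-r}(-t)$. All of them preserve $\Pp$.
\item The symbol $\sig$ stands for a sign. A \emph{dyadic} number is one of $2,4,8,\dotsc$. Unnumbered constants $C,c>0$ may change from line to line.
\end{enumerate}

\subsection{Geodesics}
For $m\le n$ and $s\le t$, the last-passage time is
\[
L_{(m,s),(n,t)}=\max\Bigl\{\sum_{r=m}^nB_r(s_{r-1},s_r): s=s_{m-1}\le s_m\le\dots\le s_n=t\Bigr\}.
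\]
Here $s_r$ is the time at which the path jumps from level $r$ to level $r+1$. A maximizing path is a \emph{geodesic}. We abbreviate $\ell(m,s;n,t)=L_{(m+1,s),(n,t)}$, so that for $m<r<n$,
\begin{equation}\label{eq:comp}
\ell(m,s;n,t)=\max_{s\le u\le t}\{\ell(m,s;r,u)+\ell(r,u;n,t)\}.
\end{equation}
The coordinatewise minimum and maximum of two paths collect the same total as the two paths. This gives the paths-crossing inequality
\begin{equation}\label{eq:cross}
\ell(m,u';n,z)-\ell(m,u;n,z)\le\ell(m,u';n,z')-\ell(m,u;n,z')\qquad(u\le u'\le z\le z').
\end{equation}
It also shows that if the endpoint of a geodesic is moved to the left, then some geodesic to the new endpoint lies weakly to the left of the old one.

An infinite up-right path is described by its nondecreasing jump times $\tau_r\in[-\infty,\infty]$. Infinite values correspond to horizontal rays. The path is a \emph{semi-infinite} or \emph{bi-infinite geodesic} if all its finite portions are geodesics. It is \emph{trivial} if it is entirely horizontal or entirely vertical, and \emph{$\theta$-directed} if $\tau_n/n\to\theta$. Two paths \emph{coalesce} if their jump times eventually agree.

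The variable $L_{(1,0),(k,1)}$ has the law of the top eigenvalue of a $k\times k$ GUE matrix \cite{Bar}. By \cite{LR},
\begin{equation}\label{eq:tail}
\Pp\bigl(|L_{(1,0),(k,1)}-2\sqrt k|\ge xk^{-1/6}\bigr)\le Ce^{-cx^{3/2}}\qquad(k\ge1,\ 0<x\le k^{2/3}).
\end{equation}

\subsection{Queuing maps}
Let $B,Z$ be continuous functions that vanish at $0$, with $B-Z\to-\infty$ at $+\infty$. Set $S(t)=\sup_{s\ge t}(B-Z)(s)$ and
\begin{equation}\label{eq:QDR}
Q(Z,B)=S-(B-Z),\qquad D(Z,B)=B+S(0)-S,\qquad R(Z,B)=Z+S-S(0).
\end{equation}
These are the maps of \cite{SSa}. The next statement is the Brownian version of Burke's theorem, together with its inversion. Adding a common drift to $B$ and $Z$ reduces it to the form in the references.

\begin{theorem}[\cite{OY}; {\cite[Theorems C.2, D.1 and Lemmas B.1, D.2]{SSa}}]\label{thm:burke}
Let $B,Z$ be independent two-sided Brownian motions with drifts $a<b$. Set $B'=D(Z,B)$ and $Z'=R(Z,B)$.
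\begin{enumerate}
\item\label{burke1} $B'$ and $Z'$ are independent Brownian motions with drifts $b$ and $a$. For fixed $t$, their increments on $[t,\infty)$ are independent of $Q(Z,B)(t)$, which is exponential with rate $b-a$.
\item\label{burke2} With $\check f(t)=f(-t)$, almost surely $\check B=D(\check Z',\check B')$ and $\check Z=R(\check Z',\check B')$.
\end{enumerate}
\end{theorem}

\subsection{Busemann functions}
An \emph{eternal solution} is a continuous function $H:\Z\times\R\to\R$ such that
\[
H(r,u)=\sup_{s\ge u}\{B_r(u,s)+H(r+1,s)\}\qquad\text{for all }(r,u).
\]
We write $h^H_r(t)=H(r,0)-H(r,t)$. A semi-infinite path is an \emph{$H$-geodesic} if $H(r,\tau_{r-1})=B_r(\tau_{r-1},\tau_r)+H(r+1,\tau_r)$ on each of its levels $r$.

Let $\B^{\theta\sig}(\mathbf x,\mathbf y)$, $\theta>0$, be the Busemann process of \cite{SSa}. Set $H^{\theta\sig}(\mathbf x)=\B^{\theta\sig}(\mathbf x,\mathbf 0)$ and $h_r^{\theta\sig}(t)=H^{\theta\sig}(r,0)-H^{\theta\sig}(r,t)$. The $H^{\theta\sig}$-geodesics are the \emph{$\theta\sig$ Busemann geodesics}.

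\begin{theorem}[{\cite[Theorems 3.1, 3.5, 3.7, 4.3, 4.5]{SSa}}]\label{thm:SS}
Parts \ref{ss1}--\ref{ss3} hold almost surely for all directions and signs at once.
\begin{enumerate}
\item\label{ss1} $H^{\theta\sig}$ is an eternal solution, and its geodesics are $\theta$-directed semi-infinite geodesics. There is a leftmost one from each point $(m,u)$, and its jump times are nondecreasing in $u$.
\item\label{ss2} For $\gamma<\theta$, $h_r^{\theta+}\preceq h_r^{\theta-}\preceq h_r^{\gamma+}$. The functions $h_r^{\gamma\sig}$ converge to $h_r^{\theta-}$ as $\gamma\nearrow\theta$ and to $h_r^{\theta+}$ as $\gamma\searrow\theta$.
\item\label{ss3} Each non-trivial semi-infinite geodesic is $\theta$-directed for some $\theta\in(0,\infty)$. If $z_n/n\to\theta$, the geodesics from a given point to $(n,z_n)$ have bounded jump times on each given level.
\item\label{ss4} For fixed $\theta$, almost surely $\B^{\theta\pm}(\mathbf x,\mathbf y)=\lim_n[L_{\mathbf x,(n,z_n)}-L_{\mathbf y,(n,z_n)}]$ for all $\mathbf x,\mathbf y$ and all sequences with $z_n/n\to\theta$. We then drop the sign. Each $h_r^\theta$ is a Brownian motion with drift $\theta^{-1/2}$.
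\item\label{ss5} For fixed $\theta$, almost surely $h_r^\theta=D(h^\theta_{r+1},B_r)$. The \emph{dual environment} $X_{r+1}=R(h_{r+1}^\theta,B_r)$, $r\in\Z$, has law $\Pp$, and $\{X_r\}_{r\ge2}$ is independent of $h_1^\theta$.
\end{enumerate}
\end{theorem}

\begin{lemma}[{\cite[Lemma 4.7]{ARS}; \cite[Lemma 7.9]{SSa}}]\label{lem:p2l}
Let $\bX$ have law $\Pp$, and let $Y_n$ be Brownian motions with drift $\nu>0$, with arbitrary dependence on $\bX$ and on each other. Fix $(m,s)$. Almost surely, $z\mapsto L_{(m,s),(n,z)}(\bX)-Y_n(z)$ has a maximizer for all large $n$, and any such maximizers $z_n$ satisfy $z_n/n\to\nu^{-2}$.
\end{lemma}

\begin{theorem}[{\cite[Theorems 2.5, 2.8]{SSb}}]\label{thm:coal}
Almost surely, $\Theta=\{\theta:\B^{\theta-}\ne\B^{\theta+}\}$ is countable and dense in $(0,\infty)$. For each $\theta$ and $\sig$, all $\theta\sig$ Busemann geodesics coalesce. For $\theta\in\Theta$, the $\theta-$ and $\theta+$ families do not coalesce with each other.
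\end{theorem}

\subsection{Dynamics}
The Cameron--Martin norm is given by $\|\mathbf f\|^2=\sum_r\int f_r'(u)^2\,du$. Let $\mathbb D^{1,2}$ be the associated Gaussian Sobolev space, with gradient $\nabla$. We call $F:\Omega\to\R$ \emph{$a$-Lipschitz} if it is continuous and $|F(\bB+\mathbf f)-F(\bB)|\le a\|\mathbf f\|$ for all $\bB$ and $\mathbf f$. Such an $F$ lies in $\mathbb D^{1,2}$, with $|\nabla F|\le a$. Moreover $\nabla\varphi(F)=\varphi'(F)\nabla F$ for smooth $\varphi$ with bounded derivative \cite[Chapter 5]{Bog}. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lip}
\ell(m,s;n,t)\ \text{ is }\ \sqrt{t-s}\text{-Lipschitz}.
\end{equation}

\begin{definition}\label{def:dyn}
An \emph{admissible dynamics} is a stationary reversible Markov process $\{\bB^t\}_{t\in\R}$ on $\Omega$, with marginal $\Pp$ and right-continuous paths, such that
\begin{equation}\label{eq:adm}
\Ee\bigl[(F(\bB^t)-F(\bB^0))^2\bigr]\le2t\,\Ee|\nabla F|^2\qquad(t>0,\ F\in\mathbb D^{1,2}).
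\end{equation}
\end{definition}

There are two main examples. In the \emph{Ornstein--Uhlenbeck dynamics} of \cite{GH}, the process is Gaussian and each increment has correlation $e^{-|t-t'|}$ with itself at times $t,t'$. In the \emph{resampling dynamics} of \cite{Bha,Bhb}, the increments of each $B_r$ on each block $[i,i+1]$ are resampled independently at rate one.

To check \eqref{eq:adm}, take an orthonormal basis of $L^2(\Z\times\R)$ whose elements are each supported on one block, and expand $F$ in the corresponding products of Hermite polynomials. A normalized product of degree $d$ contributes $d$ to $\Ee|\nabla F|^2$. If it involves $k\le d$ blocks, it is an eigenfunction of the two semigroups with eigenvalues $e^{-dt}$ and $e^{-kt}$. Its contribution to the left side of \eqref{eq:adm} is thus at most $2dt$.

\section{Main results}\label{sec:main}

\subsection{Bi-infinite geodesics}

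\begin{theorem}\label{thm:bi}
Let $\{\bB^t\}$ be an admissible dynamics, for example the resampling or the Ornstein--Uhlenbeck dynamics. With probability one, for every $t\in\R$, every bi-infinite geodesic in the environment $\bB^t$ is a horizontal or a vertical line.
\end{theorem}

\begin{remark}
The process that is constant in time is admissible. Hence Theorem \ref{thm:bi} contains the static statement in all directions, and in particular \cite[Theorem 3.1(vi)]{SSa}. It also shows that the sets of exceptional times studied in \cite{Bha,Bhb} are empty.
\end{remark}

\subsection{Semi-infinite geodesics}
Call an eternal solution $H$ a \emph{$\theta$-solution} if $h_r^{\theta+}\preceq h_r^H\preceq h_r^{\theta-}$ for all $r\in\Z$.

\begin{theorem}\label{thm:semi}
On one event of probability one, the following hold for every $\theta\in(0,\infty)$.
\begin{enumerate}
\item\label{s1}{\rm(Eternal solutions)} The $\theta$-solutions are exactly the functions
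\begin{equation}\label{eq:max}
(H^{\theta-}+\alpha)\vee(H^{\theta+}+\beta),\qquad\alpha,\beta\in[-\infty,\infty)\text{ not both }-\infty.
\end{equation}
\item\label{s2}{\rm(Busemann limits)} Let $z_n/n\to\theta$. Each subsequence of the functions $\mathbf x\mapsto L_{\mathbf x,(n,z_n)}-L_{\mathbf 0,(n,z_n)}$ has a further subsequence that converges locally uniformly to a function of the form \eqref{eq:max}.
\item\label{s3}{\rm(Geodesics)} Every $\theta$-directed semi-infinite geodesic is a $\theta-$ or a $\theta+$ Busemann geodesic.
\item\label{s4}{\rm(Coalescence)} The $\theta$-directed semi-infinite geodesics form one coalescence class if $\theta\notin\Theta$, and exactly two if $\theta\in\Theta$.
\end{enumerate}
\end{theorem}

\begin{remark}
The new content concerns $\theta\in\Theta$. With Theorem \ref{thm:SS}\ref{ss3}, the two theorems list all infinite geodesics of static BLPP: the horizontal and vertical rays and lines, and the Busemann geodesics.
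\end{remark}

\section{Proofs for the Busemann process}\label{sec:buse}

It is convenient to index Busemann functions by their drift. For deterministic $\nu>0$, set $g_r^\nu=h_r^\theta$ with $\theta=\nu^{-2}$, and $g^\nu=g_1^\nu$. Then $g_r^\mu\preceq g_r^\nu$ for $\mu<\nu$.

A \emph{stack} is a finite sequence $(Y_1,\dots,Y_k)$ of continuous functions, with $Y_1$ at the bottom. A \emph{swap} replaces two adjacent lines $(Y_i,Y_{i+1})$ by $(D(Y_{i+1},Y_i),R(Y_{i+1},Y_i))$. By Lemma \ref{lem:iso}, a swap preserves all last-passage times from the bottom line to the top line of the stack.

\subsection{Eternal solutions and the dual environment}
Fix $\mu>0$, and let $\bX$ be the dual environment for the direction $\mu^{-2}$. Let $Z^\nu$ be the function $g_2^\nu$ computed in the environment $\bX$. By Theorem \ref{thm:SS}\ref{ss4}--\ref{ss5}, the family $\{Z^\nu\}$ is independent of $g^\mu$ and has the law of $\{g^\nu\}$.

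\begin{lemma}\label{lem:dual}
Almost surely, for every $\lambda>\mu$ and every $\lambda^{-2}$-solution $H$, there is a continuous function $Z$ such that
\[
h_1^H=D(Z,g^\mu)\qquad\text{and}\qquad Z^\nu\preceq Z\preceq Z^{\nu'}\ \text{ for all rational }0<\nu<\lambda<\nu'.
\]
In particular, for fixed $\lambda>\mu$, almost surely $g^\lambda=D(Z^\lambda,g^\mu)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:SS}\ref{ss5}, successive swaps turn the stack $(B_1,\dots,B_{n-1},g_n^\mu)$ into $(g_1^\mu,X_2,\dots,X_n)$. Hence, for $u\le z$,
\[
\max_{u\le y\le z}\{L_{(1,u),(n-1,y)}(\bB)+g_n^\mu(y,z)\}=\max_{u\le s\le z}\{g^\mu(u,s)+L_{(2,s),(n,z)}(\bX)\}.
\]
Add $H(n,z)$ and take the supremum over $z$. Since $g_n^\mu+H(n,\cdot)$ is nonincreasing, the left side becomes $\sup_y\{L_{(1,u),(n-1,y)}+H(n,y)\}=H(1,u)$. Therefore
\begin{equation}\label{eq:F}
F(u):=H(1,u)+g^\mu(u)=\sup_{s\ge u}\{g^\mu(s)+\wh H_n(s)\},\quad\text{where}\quad\wh H_n(s)=\sup_{z\ge s}\{L_{(2,s),(n,z)}(\bX)+H(n,z)\}.
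\end{equation}
In particular $\wh H_n(s)\le H(1,s)$.

Fix rational $\nu<\lambda<\nu'$ and an integer $b>0$. Let $z_n'$ maximize $L_{(2,-b),(n,z)}(\bX)-g_n^{\nu'}(z)$, and let $z_n$ maximize $L_{(2,b),(n,z)}(\bX)-g_n^\nu(z)$. By Lemma \ref{lem:p2l}, $z_n'/n\to(\nu')^{-2}$ and $z_n/n\to\nu^{-2}$, so $b<z_n'<z_n$ for large $n$. By \eqref{eq:cross} and $g_n^\nu\preceq h_n^H\preceq g_n^{\nu'}$, the supremum defining $\wh H_n(s)$ is attained in $[z_n',z_n]$ for each $s\in[-b,b]$. Using \eqref{eq:cross} again, for $-b\le s<s'\le b$,
\[
L_{(2,s),(n,z_n)}(\bX)-L_{(2,s'),(n,z_n)}(\bX)\le\wh H_n(s)-\wh H_n(s')\le L_{(2,s),(n,z'_n)}(\bX)-L_{(2,s'),(n,z'_n)}(\bX).
\]
The two bounds converge to $Z^\nu(s,s')$ and $Z^{\nu'}(s,s')$ by Theorem \ref{thm:SS}\ref{ss4}. Also $X_2\preceq-\wh H_n$. By Lemma \ref{lem:helly}, along a subsequence, $\wh H_n(0)-\wh H_n$ converges locally uniformly to a function $Z$ that satisfies the stated bounds. We may also assume $\wh H_n(0)\to k\in[-\infty,\infty)$.

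For $u\le b$, split the supremum in \eqref{eq:F} at $b$ and pass to the limit:
\[
F(u)=\Bigl(k+\max_{[u,b]}(g^\mu-Z)\Bigr)\vee F(b).
\]
For rational $\nu\in(\mu,\lambda)$ we have $F(b)\le F(0)+g^\mu(b)-g^\nu(b)\to-\infty$ as $b\to\infty$. Thus $k$ is finite and $F(u)=k+\sup_{[u,\infty)}(g^\mu-Z)$. By \eqref{eq:QDR}, this says $h_1^H=D(Z,g^\mu)$.

For fixed $\lambda$, Theorem \ref{thm:SS}\ref{ss2} and \ref{ss4} applied to $\bX$ force $Z=Z^\lambda$.
\end{proof}

\subsection{The joint law}
Define $\D(Y_1)=Y_1$ and $\D(Y_1,\dots,Y_k)=D(\D(Y_2,\dots,Y_k),Y_1)$. Part \ref{j1} of the next lemma is from \cite{SSb}. Part \ref{j2} is a form of Shen's independence property \cite{Shen}, and part \ref{j3} is the reflection symmetry of the stationary horizon \cite{BSS}. We include a proof by sorting the stack, a device from \cite{BBO,DV}.

\begin{lemma}\label{lem:joint}
Let $0<\lambda_1<\dots<\lambda_k$, and let $Y_i$ be independent Brownian motions with drifts $\lambda_i$.
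\begin{enumerate}
\item\label{j1} $(g^{\lambda_i})_{i\le k}$ has the law of $(\D(Y_1,\dots,Y_i))_{i\le k}$.
\item\label{j2} For each $p$, the families $(g^{\lambda_i}|_{(-\infty,0]})_{i\le p}$ and $(g^{\lambda_i}|_{[0,\infty)})_{i\ge p}$ are independent.
\item\label{j3} For $a>\lambda_k$, the family $(t\mapsto g^{\lambda_i}(-t)+at)_{i\le k}$ has the law of $(g^{a-\lambda_i})_{i\le k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Part \ref{j1}:} Use induction on $k$ and Lemma \ref{lem:dual} with $\mu=\lambda_1$.

\medskip\noindent\textbf{Parts \ref{j2}--\ref{j3}:} Set $\eta_i=\D(Y_1,\dots,Y_i)$. We allow only swaps in which the upper line has the larger drift. By Theorem \ref{thm:burke}\ref{burke1}, such a swap exchanges the two drifts and leaves the lines independent Brownian motions. We claim:

\smallskip
$(*)$ If a sequence of such swaps brings the drift $\lambda_i$ to the bottom, then the bottom line is $\eta_i$.
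\smallskip

No larger drift gets below $\lambda_i$ during the sequence, since $\lambda_i$ could not pass it again. So $\lambda_i$ only moves down. Suppose it is at position $q\ge2$ of the current stack $(Y'_1,\dots,Y'_k)$. Up to an additive constant, $-\D(Y_1',\dots,Y_q')(u)$ equals $\sup_{z\ge u}\{L_{(1,u),(q-1,z)}(\mathbf Y')-Y'_q(z)\}$. Hence this function is unchanged by swaps below position $q$ and by swaps above it. When $\lambda_i$ moves down to position $q-1$, the function becomes $\D$ of the first $q-1$ new lines, by the definition of $\D$. This proves $(*)$.

Now sort the stack: bring $\lambda_2$ to the bottom, then $\lambda_3$, and so on. Let $\mathbf Y^{(p)}$ be the stack when $\lambda_p$ has reached the bottom. By $(*)$, its bottom line is $\eta_p$.

By \eqref{eq:QDR}, the output of a swap on $[0,\infty)$ depends only on its input on $[0,\infty)$. By Theorem \ref{thm:burke}\ref{burke2}, the input on $(-\infty,0]$ is a function of the output on $(-\infty,0]$. The two families in \ref{j2} are therefore functions of the restrictions of $\mathbf Y^{(p)}$ to the two half-lines, which are independent.

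For \ref{j3}, reflect $\mathbf Y^{(k)}$ by $t\mapsto-t$. The result has increasing drifts $-\lambda_k<\dots<-\lambda_1$. By Theorem \ref{thm:burke}\ref{burke2}, the same swaps in reverse order sort this stack, and they bring $\check\eta_k,\dots,\check\eta_1$ to the bottom in turn. Apply $(*)$ to the reflected stack. Adding $at$ to all lines commutes with swaps, so \ref{j1} finishes the proof.
\end{proof}

\subsection{A comparison across scales}
The next lemma replaces Busemann functions of several directions by one Brownian motion. A related negative association property for exponential weights is the subject of \cite{BS}.

\begin{lemma}\label{lem:peel}
Let $0<\nu_0<\dots<\nu_J$ and $u_0>\dots>u_J>u_{J+1}=0$, and set $I_j=(u_{j+1},u_j]$. Let $U$ be a Brownian motion started from $0$ with drift $\nu_j$ on $I_j$. For every function $a:(0,u_0]\to(-\infty,\infty]$,
\[
\Pp\bigl(g^{\nu_j}\ge a\text{ on }I_j\text{ for all }0\le j\le J\bigr)\le\Pp\bigl(U\ge a\text{ on }(0,u_0]\bigr).
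\]
\end{lemma}

\begin{proof}
We use induction on $J$. The case $J=0$ is an equality. Let $E$ be the event on the left restricted to $j=0$, and let $E'$ be the event restricted to $j\ge1$. Apply Lemma \ref{lem:dual} with $\mu=\nu_0$, and set $\phi_j=g^{\nu_0}-Z^{\nu_j}$. For $j\ge1$ and $0\le t\le u_1$,
\[
g^{\nu_j}(t)=g^{\nu_0}(t)+\Bigl(\max_{[0,t]}\phi_j-\sup_{[t,\infty)}\phi_j\Bigr)^+.
\]
Condition on all $Z^{\nu_j}$ and on $g^{\nu_0}|_{[0,u_1]}$. The remaining randomness is the Brownian motion $\zeta(s)=g^{\nu_0}(u_1,u_1+s)$, $s\ge0$. The event $E$ is increasing in $\zeta$, and by the display $E'$ is decreasing in $\zeta$.

By Lemma \ref{lem:harris}, $\Pp(E\cap E')$ does not decrease if, in $E$, we replace $\zeta$ by an independent copy $\zeta'$. Since $g^{\nu_0}(u_1)\le g^{\nu_1}(u_1)$, we get
\[
\Pp(E\cap E')\le\Pp\Bigl(E'\cap\Bigl\{g^{\nu_1}(u_1)\ge\sup_{0<s\le u_0-u_1}[a(u_1+s)-\zeta'(s)]\Bigr\}\Bigr).
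\]
Given $\zeta'$, the last event has the form in the lemma for the indices $1,\dots,J$, with the value $a(u_1)$ increased. Apply the induction hypothesis. Appending $\zeta'$ at time $u_1$ to the Brownian motion that it provides gives $U$.
\end{proof}

\section{Proofs of the results for semi-infinite geodesics}\label{sec:semi}

The main step is a local version of Theorem \ref{thm:semi}\ref{s1}.

\begin{lemma}\label{lem:local}
Fix $I=[-b,b]$. Almost surely, for every $\theta>0$ and every $\theta$-solution $H$, there are $\alpha,\beta\in\R$ such that $H=(H^{\theta-}+\alpha)\vee(H^{\theta+}+\beta)$ on $\{1\}\times I$.
\end{lemma}

\begin{proof}
It suffices to treat $\lambda=\theta^{-1/2}<K$ for a fixed $K$. Let $\delta=2^{-k}$ and $\mu\in\delta\Z\cap(0,K]$, and set $\nu=\mu+\delta$ and $\nu'=\mu+3\delta$. With $Z^\nu,Z^{\nu'}$ defined from the dual environment of $\mu$, let
\[
A_{\mu,\delta}=\{\text{neither }Z^{\nu'}-Z^\nu\text{ nor }g^{\nu'}-g^\mu\text{ is constant on }I\}.
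\]
We first show that $\Pp(A_{\mu,\delta})\le C\delta^2$, with $C$ depending only on $b$ and $K$. By Lemmas \ref{lem:dual} and \ref{lem:joint}\ref{j1}, we may write
\[
g^\mu=Y_1,\qquad Z^\nu=Y_2,\qquad Z^{\nu'}=D(Y_3,Y_2),\qquad g^{\nu'}=D(Z^{\nu'},Y_1),
\]
for independent Brownian motions $Y_1,Y_2,Y_3$ with drifts $\mu,\nu,\nu'$. Let $\osc$ denote oscillation on $I$. By \eqref{eq:QDR}, if $D(Z,B)-B$ is not constant on $I$, then $Q(Z,B)(b)\le\osc B+\osc Z$. Also $\osc D(Z,B)\le2\osc B+\osc Z$ in all cases. So on $A_{\mu,\delta}$, both
\[
q_1=Q(Y_3,Y_2)(b)\qquad\text{and}\qquad q_2=Q(Z^{\nu'},Y_1)(b)
\]
are at most $\xi=2\sum_i\osc Y_i$. The pair $(q_1,q_2)$ depends only on increments to the right of $b$, so it is independent of $\xi$. By Theorem \ref{thm:burke}\ref{burke1}, $q_1$ and $q_2$ are independent exponentials with rates $2\delta$ and $3\delta$. Hence $\Pp(A_{\mu,\delta})\le6\delta^2\Ee\xi^2\le C\delta^2$.

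There are at most $K/\delta$ values of $\mu$. By the Borel--Cantelli lemma, almost surely no $A_{\mu,\delta}$ occurs once $k$ is large. Given $\lambda$, we can therefore choose $\mu,\delta$ with $\nu<\lambda<\nu'$ such that $A_{\mu,\delta}$ fails.

Suppose that $g^{\nu'}-g^\mu$ is constant on $I$. Then all $\theta$-solutions agree on $\{1\}\times I$ up to constants, and we are done.

Otherwise $Z^{\nu'}-Z^\nu$ is constant on $I$. For any $\theta$-solution $H$, the function $Z$ of Lemma \ref{lem:dual} then differs from $Z^\nu$ by a constant on $I$. Set $\Psi(u)=\max_{[u,b]}(g^\mu-Z^\nu)$. By \eqref{eq:QDR}, there is a number $k_H\in[\Psi(b),\Psi(-b)]$ such that
\[
H(1,u)+g^\mu(u)=\text{constant}+\Psi(u)\vee k_H\qquad(u\in I).
\]
Let $k_\pm$ be these numbers for $H^{\theta\pm}$. The displayed function decreases by $\Psi(-b)-k_H$ across $I$. So $h_1^{\theta+}\preceq h_1^H\preceq h_1^{\theta-}$ gives $k_-\le k_H\le k_+$. The conclusion follows from the identity
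\[
\Psi\vee k_H=(\Psi\vee k_-)\vee\bigl((\Psi\vee k_+)-(k_+-k_H)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
\textbf{Part \ref{s1}:} A maximum of two eternal solutions is an eternal solution. Since $H^{\theta+}-H^{\theta-}$ is nondecreasing on each level, every function \eqref{eq:max} is a $\theta$-solution.

Conversely, let $H$ be a $\theta$-solution. By translation invariance, Lemma \ref{lem:local} holds on every level $r$ and for every integer $b$. Its constants are bounded above by the values of $H-H^{\theta\pm}$ at $(r,0)$. Letting $b\to\infty$ along a subsequence, we find that $H$ has the form \eqref{eq:max} on all of level $r$, with constants $\alpha_r,\beta_r$. Both sides are eternal solutions, so they agree on all lower levels too. For $r\ge0$, the constants $\alpha_r,\beta_r$ are then bounded above by $H(\mathbf 0)$. Let $r\to\infty$ along a subsequence.

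\medskip\noindent\textbf{Part \ref{s2}:} Set $F_n(\mathbf x)=L_{\mathbf x,(n,z_n)}-L_{\mathbf 0,(n,z_n)}$. The differences $F_n(r,s)-F_n(r,t)$ and $F_n(r,0)-F_n(r+1,0)$ are monotone in $z_n$, by \eqref{eq:cross} and \cite[Lemma A.4]{SSa}. Compare $z_n$ with $\gamma n$ for rational $\gamma$ on either side of $\theta$, and use Theorem \ref{thm:SS}\ref{ss2} and \ref{ss4}. It follows that the second difference is bounded, and that all limit points of the first lie in $[h_r^{\theta+}(s,t),h_r^{\theta-}(s,t)]$ for $s<t$.

Since $B_r\preceq-F_n(r,\cdot)$, Lemma \ref{lem:helly} gives a subsequence that converges locally uniformly to some $H$ with $h_r^{\theta+}\preceq h_r^H\preceq h_r^{\theta-}$. In the identity $F_n(r,u)=\max_s\{B_r(u,s)+F_n(r+1,s)\}$, the maximizers are bounded by Theorem \ref{thm:SS}\ref{ss3}. Hence $H$ is a $\theta$-solution, and Part \ref{s1} applies.

\medskip\noindent\textbf{Part \ref{s3}:} Let $\tau$ be a $\theta$-directed geodesic, and apply Part \ref{s2} with $z_n=\tau_n$. Along $\tau$ we have $F_n(r,\tau_{r-1})=B_r(\tau_{r-1},\tau_r)+F_n(r+1,\tau_r)$. So $\tau$ is an $H$-geodesic for a limit $H$ of the form \eqref{eq:max}. One of the two terms in \eqref{eq:max}, call it $H'$, equals $H$ at $(r+1,\tau_r)$ for infinitely many $r$. For each such $r$,
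\[
H'(r,\tau_{r-1})\ge B_r(\tau_{r-1},\tau_r)+H'(r+1,\tau_r)=H(r,\tau_{r-1})\ge H'(r,\tau_{r-1}).
\]
Equality thus holds throughout, and it propagates down to the start of $\tau$. Hence $\tau$ is an $H'$-geodesic.

\medskip\noindent\textbf{Part \ref{s4}:} Combine Part \ref{s3} with Theorem \ref{thm:coal}.
\end{proof}

\section{Proofs of the results for bi-infinite geodesics}\label{sec:bi}

\subsection{Polar sets}
For $A\subseteq\Omega$, let $\Cp(A)$ be the supremum, over admissible dynamics, of the outer probability that $\bB^t\in A$ for some $t\in[0,1]$. Call $A$ \emph{polar} if $\Cp(A)=0$. By stationarity, Theorem \ref{thm:bi} says that the set of environments with a non-trivial bi-infinite geodesic is polar.

The function $\Cp$ dominates $\Pp$, is countably subadditive, and satisfies Fatou's inequality
\[
\Cp(\liminf A_k)\le\liminf\Cp(A_k).
\]
It is invariant under the symmetries of $\Omega$. Indeed, these preserve $\Pp$ and the Cameron--Martin norm, so they map admissible dynamics to admissible dynamics.

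By Lemma \ref{lem:maximal}, if $F\in\mathbb D^{1,2}$ is continuous and $F\ge1$ on $A$, then
\begin{equation}\label{eq:cap}
\Cp(A)\le C\bigl(\Ee F^2+\Ee|\nabla F|^2\bigr).
\end{equation}
Taking for $F$ a smooth cutoff of an $a$-Lipschitz function $\Phi$ gives
\begin{equation}\label{eq:caplip}
\Cp(\Phi\ge x+1)\le C(1+a^2)\,\Pp(\Phi\ge x).
\end{equation}

\subsection{Regular environments}
In the rest of this section, $N$ and $N_0$ are dyadic, and
\[
\ve_N=(N^{-1}\log N)^{1/3}.
\]
Let $C_0$ be a large absolute constant. We say that $\bB$ is \emph{$(\kappa,N_0)$-regular} if
\begin{equation}\label{eq:reg}
\bigl|\ell(m,s;n,t)-2\sqrt{(n-m)(t-s)}\bigr|\le C_0\sqrt\kappa\,N\ve_N^2
\end{equation}
for all $N\ge N_0$, all $m<n$ in $\{-N,0,N,2N\}$, and all $-\kappa N\le s\le t\le\kappa N$.

\begin{lemma}\label{lem:reg}
If $C_0$ is large enough, then $\Cp(\bB\text{ is not }(\kappa,N_0)\text{-regular})\le CN_0^{-2}$, uniformly in $\kappa>0$.
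\end{lemma}

\begin{proof}
By scaling, take $\kappa=1$. Let $\Phi_N$ be the maximum of the left side of \eqref{eq:reg}, divided by $N\ve_N^2=N^{1/3}(\log N)^{2/3}$.

Apply \eqref{eq:tail} and Brownian scaling, with $x$ a large multiple of $(\log N)^{2/3}$, to the $O(N^{10})$ choices with $s,t\in N^{-4}\Z$. Outside an event of probability $CN^{-3}$, the left side of \eqref{eq:reg} is at most $CN\ve_N^2$ for all of them. Outside another such event, each of the $3N$ relevant lines oscillates by at most $1/N$ on every subinterval of $[-N,N]$ of length $N^{-4}$. Rounding $s$ down and $t$ up to the grid then changes the left side of \eqref{eq:reg} by at most $C$.

Thus $\Pp(\Phi_N\ge C_0-1)\le CN^{-3}$ for large $C_0$. By \eqref{eq:lip}, $\Phi_N$ is $2N^{1/6}$-Lipschitz. Apply \eqref{eq:caplip} and sum over $N\ge N_0$.
\end{proof}

The next lemma is a deterministic form of Newman's straightness argument \cite{New}.

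\begin{lemma}\label{lem:straight}
There are absolute constants $C_1,C_2,N_*$ such that the following hold whenever $\bB$ is $(\kappa,N_0)$-regular and $N_0\ge N_*$.
\begin{enumerate}
\item\label{st1} Let $N\ge N_0$. Suppose a geodesic has jump times $x_0\le x_1\le x_2$ in $[-\kappa N,\kappa N]$ on the levels $0,N,2N$, or on the levels $-N,0,N$. Then $|x_0-2x_1+x_2|\le C_1\kappa N\ve_N$.
\item\label{st2} Let $\{\tau_r\}_{r\ge0}$ be the finite jump times of a semi-infinite geodesic from $(1,\tau_0)$, with $|\tau_0|\le\kappa N_0/8$. Set $\rho_N=(\tau_N-\tau_0)/N$. If $\rho_N\le\kappa/8$ for some $N\ge N_0$, then $\rho_N$ has a limit $\theta$, and $|\rho_N-\theta|\le C_2\kappa\ve_N$ for all $N\ge N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Part \ref{st1}:} Set $a=x_1-x_0$ and $b=x_2-x_1$, and assume $a+b>0$. Passage times add along a geodesic, so \eqref{eq:reg} gives
\[
3C_0\sqrt\kappa\,N\ve_N^2\ge2\sqrt N\bigl(\sqrt{2(a+b)}-\sqrt a-\sqrt b\bigr)\ge\frac{\sqrt N\,(a-b)^2}{(2(a+b))^{3/2}}\ge\frac{(a-b)^2}{8\kappa^{3/2}N}.
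\]
Take $C_1=\sqrt{24C_0}$.

\medskip\noindent\textbf{Part \ref{st2}:} Choose $N_*$ so that $C_1\sum_{N\ge N_*}\ve_N\le1/8$. We claim that for $N\ge N_0$,
\begin{equation}\label{eq:step}
\rho_N\wedge\rho_{2N}\le\kappa/4\quad\Longrightarrow\quad|\rho_N-\rho_{2N}|\le C_1\kappa\ve_N.
\end{equation}
By Part \ref{st1}, it suffices to show $\tau_{2N}\le\kappa N$. This is clear if $\rho_{2N}\le\kappa/4$. Suppose instead that $\rho_N\le\kappa/4$ and $\tau_{2N}>\kappa N$. Some geodesic from $(1,\tau_0)$ to $(2N,\kappa N)$ lies weakly to the left of $\tau$. Applying Part \ref{st1} to it gives
\[
\tau_N-\tau_0\ge\tfrac12(\kappa N-\tau_0)-\tfrac1{16}\kappa N\ge\tfrac38\kappa N,
\]
a contradiction. This proves \eqref{eq:step}.

Start from an $N$ with $\rho_N\le\kappa/8$ and use \eqref{eq:step} inductively, upward and downward. We get $\rho_N\le\kappa/4$ for all $N\ge N_0$. Now sum the bounds in \eqref{eq:step}.
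\end{proof}

\subsection{The defect}
Fix an integer $K\ge2$. Let $N(K)\ge K$ be a dyadic number such that $K\ve_N\le1/(2K)$ for all $N\ge N(K)$. For $s\le0\le t$, set
\[
\Delta_N(s,t)=\ell(-N,s;N,t)-\ell(-N,s;0,0)-\ell(0,0;N,t)\ge0.
\]
This is the cost of forcing a path to jump from level $0$ to level $1$ at time $0$. For $n\ge N(K)$, define
\begin{equation}\label{eq:G}
G_n=\min_{\theta\in[1/K,K]}\ \max_{N(K)\le N\le n}\ \min_{\substack{|s+\theta N|\le KN\ve_N\\|t-\theta N|\le KN\ve_N}}\ \frac{(\Delta_N(s,t)-K)^+}{\sqrt N}.
\end{equation}
Here $-2KN\le s<0<t\le2KN$. So by \eqref{eq:lip}, $G_n$ is $6\sqrt K$-Lipschitz for every $n$. Let
\[
A_K=\{G_n=0\text{ for all }n\ge N(K)\}.
\]

\begin{lemma}\label{lem:reduce}
Outside a polar set, every environment with a non-trivial bi-infinite geodesic belongs to $\bigcup_KA_K$.
\end{lemma}

\begin{proof}
Call $\bB$ \emph{tame} if it has the following properties:
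\begin{enumerate}[label=\rm(\alph*),ref=\rm(\alph*)]
\item\label{ta} $B_0-B_1$ is unbounded above on $[0,\infty)$;
\item\label{tb} for some $N_0\ge N_*$, $\bB$ is $(2^k,N_0)$-regular for infinitely many integers $k>0$;
\item\label{tc} for some $N_0\ge N_*$, $\bB$ is $(2^{-k},N_0)$-regular for infinitely many integers $k>0$.
\end{enumerate}
By Lemma \ref{lem:reg} and Fatou's inequality, the set where \ref{tb} or \ref{tc} fails has $\Cp$ at most $CN_0^{-2}$ for every $N_0\ge N_*$. Hence it is polar.

For \ref{ta}, let $V_k=\max_{k\le j\le2k}2^{-j}(B_0-B_1)(4^j)$. This function is $\sqrt2$-Lipschitz. It tends to infinity in probability, as a maximum of $k+1$ terms of a stationary ergodic Gaussian sequence. By \eqref{eq:caplip}, $\Cp(V_k\le1)\to0$. If \ref{ta} fails, then $V_k\le1$ for all large $k$, so this event is polar as well.

We may thus assume that all rational translates of $\bB$ and of $\wt\bB$ are tame. Let $\tau$ be a non-trivial bi-infinite geodesic. Then $\{-\tau_{-r}\}$ is one for $\wt\bB$.

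\medskip\noindent\textbf{Step 1: all jump times are finite.} Suppose $\tau_{r-1}$ is finite and $\tau_r=\infty$. Comparison with the path that stays on level $r-1$ until time $u$ gives $B_{r-1}(\tau_{r-1},u)\le B_r(\tau_{r-1},u)$ for all $u>\tau_{r-1}$. This contradicts \ref{ta}. The value $-\infty$ is handled by rotation. If no jump time is finite, the path is a horizontal line.

\medskip\noindent\textbf{Step 2: the path is straight.} By \ref{tb}, we can apply Lemma \ref{lem:straight}\ref{st2} with $N=N_0$ and a sufficiently large $\kappa$. Doing so for $\bB$ and for $\wt\bB$, we find $\theta,\eta\in[0,\infty)$ with
\[
\tau_N=\theta N+O(N\ve_N)\qquad\text{and}\qquad\tau_{-N}=-\eta N+O(N\ve_N).
\]
Lemma \ref{lem:straight}\ref{st1} on the levels $-N,0,N$, with $\kappa>\theta\vee\eta$, shows that $\theta=\eta$.

\medskip\noindent\textbf{Step 3: $\theta>0$.} If $\theta=0$, then $\tau_n/n\to0$ along all integers, by monotonicity. The path is not vertical, so $\tau_r\le a<\tau_{r+1}$ for some $r$ and some rational $a$. Start the path at $(r+1,a)$ and translate this point to $(1,0)$. We obtain a semi-infinite geodesic with $\tau'_0=0<\tau'_1$ and $\tau'_N/N\to0$. By \ref{tc} and Lemma \ref{lem:straight}\ref{st2}, $\tau'_{N_0}\le C_2\kappa N_0\ve_{N_0}$ for arbitrarily small $\kappa$. Hence $\tau'_{N_0}=0$, a contradiction.

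\medskip\noindent\textbf{Step 4: the defect is bounded.} Choose $k\ge1$ with $\tau_{-k}\le0\le\tau_k$. For $N>k$, alter $\tau$ only between the levels $-k$ and $k$ so that it jumps from level $0$ at time $0$. This shows $\Delta_N(\tau_{-N},\tau_N)\le\Delta_k(\tau_{-k},\tau_k)$. Together with Steps 2 and 3, it gives $\bB\in A_K$ for large $K$.
\end{proof}

\subsection{The probability of a small defect}

\begin{theorem}\label{thm:small}
For each $K$ there are $C,\sigma_0>0$ such that, for $0<\sigma\le\sigma_0$ and $n\ge\sigma^{-6}$,
\[
\Pp(G_n\le\sigma)\le C\sigma^2\log(1/\sigma).
\]
\end{theorem}

\begin{proof}
In this proof, constants depend on $K$, and $\sigma$ is small.

\medskip\noindent\textbf{Step 1: scales.} Set $\Lambda=\log(1/\sigma)$ and $\delta=\sigma^2\Lambda$. Let $J$ be the largest integer with $2^{J}\le\delta^{-4/5}$. For $0\le j\le J$, define
\[
\gamma_j=2^{j+1}\delta,\qquad u_j=2^{-5j/2}\delta^{-2},\qquad m_j=\text{the dyadic number in }[M\Lambda\gamma_j^{-3},\,2M\Lambda\gamma_j^{-3}).
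\]
Here $M$ is a large constant, fixed in Step 2. Set $u_{J+1}=0$. For small $\sigma$,
\[
\gamma_j\le2\delta^{1/5},\qquad1\le u_J<2^{5/2},\qquad\delta^{-3/5}\le m_j\le\sigma^{-6}.
\]
In particular $\log m_j\le6\Lambda$. Since also $u_j\le4\gamma_j^{-2}$,
\begin{equation}\label{eq:scales}
\ve_{m_j}\le(6/M)^{1/3}\gamma_j\qquad\text{and}\qquad u_j\le(4/M)\gamma_jm_j.
\end{equation}

Let $\kappa=32K$. Let $\mathcal R$ be the event that, for each $j$, the horizontal translates of $\bB$ and $\wt\bB$ by $\pm u_j$ are $(\kappa,m_j)$-regular. By Lemma \ref{lem:reg},
\begin{equation}\label{eq:Rc}
\Pp(\mathcal R^c)\le C\sum_jm_j^{-2}\le C\delta^{6/5}.
\end{equation}
On $\mathcal R$, Lemma \ref{lem:straight}\ref{st2} applies to any semi-infinite geodesic from $(1,\pm u_j)$ with a direction $\theta'\le2K$. Its jump time $z$ on level $m_j$ therefore satisfies
\begin{equation}\label{eq:z}
|z-\theta'm_j|\le u_j+C_2\kappa m_j\ve_{m_j}.
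\end{equation}

\medskip\noindent\textbf{Step 2: comparison with Busemann functions.} Suppose that $\mathcal R$ occurs and $G_n\le\sigma$. Let $\theta$ be a minimizer in \eqref{eq:G}. Choose $\lambda\in\delta\Z$ with $|\lambda-\theta^{-1/2}|\le\delta$. Only $C/\delta$ values of $\lambda$ can arise in this way. Since $\gamma_j\ge2\delta$, there is $c_K>0$ such that
\[
(\lambda+\gamma_j)^{-2}\le\theta-c_K\gamma_j\qquad\text{and}\qquad\theta+c_K\gamma_j\le(\lambda-\gamma_j)^{-2}\le2K.
\]
Fix $M$ so that $4/M+(C_2\kappa+K)(6/M)^{1/3}\le c_K$.

For each $j$, there are $s,t$ in the ranges of \eqref{eq:G}, with $N=m_j$, such that
\[
\Delta_{m_j}(s,t)\le\psi_j:=K+\sigma\sqrt{m_j}.
\]
Let $0\le u\le u_j$. Let $H$ be the Busemann solution with drift $\lambda+\gamma_j$, and let $z$ be the jump time on level $m_j$ of the leftmost $H$-geodesic from $(1,u)$. By \eqref{eq:scales}, \eqref{eq:z} and the monotonicity in Theorem \ref{thm:SS}\ref{ss1}, we have $u\le z\le t$. Moreover,
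\[
H(1,u)=\ell(0,u;m_j,z)+H(m_j+1,z)\quad\text{and}\quad H(1,0)\ge\ell(0,0;m_j,z)+H(m_j+1,z).
\]
Subtract these relations and use \eqref{eq:cross} to move $z$ to $t$. This gives the first inequality below:
\begin{equation}\label{eq:forward}
\begin{aligned}
\ell(0,u;m_j,t)-\ell(0,0;m_j,t)&\ge-g^{\lambda+\gamma_j}(u),\\
\ell(0,-u;m_j,t)-\ell(0,0;m_j,t)&\ge-g^{\lambda-\gamma_j}(-u).
\end{aligned}
\end{equation}
The second is proved in the same way. For it, use the geodesic with drift $\lambda-\gamma_j$ from $(1,-u)$, which satisfies $z\ge t$.

Let $\wt g^\nu$ denote the Busemann functions $g^\nu$ of the environment $\wt\bB$. They depend on the levels $r\le0$ of $\bB$, so they are independent of the $g^\nu$. The value of $\ell(0,x;m,y)$ in $\wt\bB$ is the value of $\ell(-m,-y;0,-x)$ in $\bB$. Hence \eqref{eq:forward} for $\wt\bB$, with $-s$ in place of $t$, reads
\begin{equation}\label{eq:backward}
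\begin{aligned}
\ell(-m_j,s;0,-u)-\ell(-m_j,s;0,0)&\ge-\wt g^{\lambda+\gamma_j}(u),\\
\ell(-m_j,s;0,u)-\ell(-m_j,s;0,0)&\ge-\wt g^{\lambda-\gamma_j}(-u).
\end{aligned}
\end{equation}
Add the inequalities of \eqref{eq:forward} and \eqref{eq:backward} that pass through the same point. By \eqref{eq:comp}, the left sides of both sums are at most $\Delta_{m_j}(s,t)$. Thus both of the following events occur:
\begin{align*}
E_\lambda&=\{g^{\lambda+\gamma_j}(u)+\wt g^{\lambda-\gamma_j}(-u)\ge-\psi_j\text{ for all }j\le J\text{ and }0\le u\le u_j\},\\
\wt E_\lambda&=\{\wt g^{\lambda+\gamma_j}(u)+g^{\lambda-\gamma_j}(-u)\ge-\psi_j\text{ for all }j\le J\text{ and }0\le u\le u_j\}.
\end{align*}
For deterministic $\lambda$, these events have equal probability, and they are independent by Lemma \ref{lem:joint}\ref{j2}. With \eqref{eq:Rc}, we obtain
\begin{equation}\label{eq:union}
\Pp(G_n\le\sigma)\le C\delta^{6/5}+C\delta^{-1}\max_\lambda\Pp(E_\lambda)^2.
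\end{equation}

\medskip\noindent\textbf{Step 3: reduction to one Brownian motion.} By Lemma \ref{lem:joint}\ref{j3} with $a=2\lambda$, we may replace $\wt g^{\lambda-\gamma_j}(-u)$ in $E_\lambda$ by $\wt g^{\lambda+\gamma_j}(u)-2\lambda u$. Keep the $j$th condition only on $I_j=(u_{j+1},u_j]$. Apply Lemma \ref{lem:peel} with $\nu_j=\lambda+\gamma_j$, first to $g$ conditionally on $\wt g$, and then to $\wt g$. This yields
\[
\Pp(E_\lambda)\le\Pp\bigl(U(u)+\wt U(u)-2\lambda u\ge-\psi_j\text{ for all }j\le J\text{ and }u\in I_j\bigr),
\]
where $U,\wt U$ are independent Brownian motions with drift $\lambda+\gamma_j$ on $I_j$.

Write $U(u)+\wt U(u)-2\lambda u=-\sqrt2\,W(u)+d(u)$, with $W$ a standard Brownian motion. For $u\in I_j$,
\[
d(u)\le2\sum_{i=j}^J\gamma_iu_i\le C2^{-3j/2}\delta^{-1}\qquad\text{and}\qquad\sigma\sqrt{m_j}\le\sqrt{2M\delta}\,\gamma_j^{-3/2}\le C2^{-3j/2}\delta^{-1}.
\]
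Now $2^{-3j/2}\delta^{-1}=\delta^{1/5}u_j^{3/5}$, and $u_j\le2^{5/2}(u\vee1)$ on $I_j$. By Lemma \ref{lem:barrier},
\[
\Pp(E_\lambda)\le\Pp\bigl(W(u)<C(1+\delta^{1/5}u^{3/5})\text{ for all }0\le u\le\delta^{-2}\bigr)\le C\delta.
\]
Substituting in \eqref{eq:union} gives $\Pp(G_n\le\sigma)\le C\delta=C\sigma^2\log(1/\sigma)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bi}}

\begin{proof}
By Lemma \ref{lem:reduce}, it suffices to show that each $A_K$ is polar. Let $\varphi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Fix $i_0\ge1$ with $2^{-i_0}\le\sigma_0$. For large $k$, set $n=2^{6k}$ and
\[
S_k=\sum_{i=i_0}^k\frac1i,\qquad F=\frac1{S_k}\sum_{i=i_0}^k\frac{\varphi(2^iG_n)}{i}.
\]
The function $F$ is continuous, takes values in $[0,1]$, and equals $1$ on $A_K$. Theorem \ref{thm:small} gives $\Pp(G_n\le2^{-i})\le Ci4^{-i}$ for $i_0\le i\le k$. Hence $\Ee F^2\le\Ee F\le C/S_k$.

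The gradient of the $i$th term vanishes unless $2^{-i-1}<G_n<2^{-i}$, and these events are disjoint. Since $|\nabla G_n|\le6\sqrt K$,
\[
\Ee|\nabla F|^2\le\frac C{S_k^2}\sum_{i=i_0}^k\frac{4^i}{i^2}\,\Pp(G_n\le2^{-i})\le\frac C{S_k^2}\sum_{i=i_0}^k\frac1i=\frac C{S_k}.
\]
By \eqref{eq:cap}, $\Cp(A_K)\le C/S_k$. This tends to $0$ as $k\to\infty$.
\end{proof}

\appendix

\section{Deterministic facts}

The first lemma is the two-line case of the RSK isometry; see \cite{BBO,DOV}. By \eqref{eq:comp}, it extends to a swap inside a larger stack.

\begin{lemma}\label{lem:iso}
In the setting of \eqref{eq:QDR}, write $D=D(Z,B)$ and $R=R(Z,B)$. For $a\le b$,
\[
\max_{a\le s\le b}\{B(a,s)+Z(s,b)\}=\max_{a\le s\le b}\{D(a,s)+R(s,b)\}.
\]
\end{lemma}

\begin{proof}
Set $\phi=B-Z$ and $m=\max_{[a,b]}\phi$. The claim is equivalent to $m=S(a)+S(b)+\max_{[a,b]}(\phi-2S)$. If $m\le S(b)$, then $S$ is constant on $[a,b]$ and this is clear.

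If $m>S(b)$, then $S(a)=m$, and $\phi-2S\le-S\le-S(b)$ on $[a,b]$. Equality holds at the last $s\le b$ with $\phi(s)\ge S(b)$, since $\phi(s)=S(s)=S(b)$ there.
\end{proof}

\begin{lemma}\label{lem:helly}
Let $f,f^-,f^+$ be continuous on $\R$. Let $f_n$ be defined on intervals that exhaust $\R$, with $f_n(0)=0$ and $f\preceq f_n$. Suppose that, for all $s<t$, the limit points of $f_n(s,t)$ lie in $[f^-(s,t),f^+(s,t)]$. Then a subsequence of $f_n$ converges locally uniformly to a continuous function $f_\infty$ with $f^-\preceq f_\infty\preceq f^+$.
\end{lemma}

\begin{proof}
By Helly's theorem, a subsequence of the monotone functions $f_n-f$ converges pointwise. The bounds on increments make the limit continuous. Pointwise convergence of monotone functions to a continuous limit is locally uniform.
\end{proof}

\section{Probabilistic results}

\begin{lemma}\label{lem:harris}
Let $W$ be a Brownian motion with constant drift on $[0,\infty)$. Square-integrable functionals of $W$ that are nondecreasing for the pointwise order have nonnegative covariance.
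\end{lemma}

\begin{proof}
Condition on the increments of $W$ over the grid $2^{-n}\Z\cap[0,n]$. The conditional expectations are nondecreasing functions of these independent variables. Apply the Harris inequality, and then martingale convergence.
\end{proof}

The next proof follows Novikov's method for moving boundaries \cite{Nov}.

\begin{lemma}\label{lem:barrier}
Let $W$ be a standard Brownian motion, let $A,\delta>0$, and set $f(u)=A(1+\delta^{1/5}u^{3/5})$. Then $\Pp(W<f\text{ on }[0,\delta^{-2}])\le C\delta$, where $C$ depends only on $A$.
\end{lemma}

\begin{proof}
Let $T$ be the first time at which $W=f$, and set $p(r)=\Pp(T>r)$. By optional stopping and Lemma \ref{lem:harris},
\[
A+\int_0^rf'(u)p(u)\,du=\Ee f(T\wedge r)=\Ee\bigl[(f(r)-W(r))^+\mathbf 1_{T>r}\bigr]\ge p(r)\sqrt{r/(2\pi)}.
\]
We have $\int_0^{\delta^{-2}}f'(u)u^{-1/2}\,du=6A$. Gr\"onwall's inequality, applied to $\sqrt r\,p(r)$, gives
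\[
\delta^{-1}p(\delta^{-2})\le\sqrt{2\pi}\,Ae^{6\sqrt{2\pi}A}.\qedhere
\]
\end{proof}

The last lemma uses the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem:maximal}
There is an absolute constant $C$ such that, for every admissible dynamics and every continuous $F\in\mathbb D^{1,2}$,
\[
\Ee\sup_{0\le t\le1}F(\bB^t)^2\le C\bigl(\Ee F^2+\Ee|\nabla F|^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $P$ be the transition operator for time $1/n$. For $0\le i\le n$, set $F_i=F(\bB^{i/n})$ and $\chi_i=(PF-F)(\bB^{i/n})$. The variables $d_i=F_{i+1}-F_i-\chi_i$ are martingale differences. By reversibility, the variables $d_i'=F_i-F_{i+1}-\chi_{i+1}$ are martingale differences in reverse time. By \eqref{eq:adm}, each of $d_i,d_i',\chi_i$ has second moment at most $2n^{-1}\Ee|\nabla F|^2$. Furthermore,
\[
2(F_k-F_0)=\sum_{i<k}d_i-\sum_{i<k}d_i'+\chi_0-\chi_k.
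\]
Apply Doob's inequality to the two sums, and use $\max_k\chi_k^2\le\sum_k\chi_k^2$. This gives $\Ee\max_k(F_k-F_0)^2\le C\,\Ee|\nabla F|^2$. Let $n\to\infty$ along dyadic numbers and use right-continuity.
\end{proof}

\end{document}
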